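\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{geometry,amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Physical measures for chaotically driven systems]{Finiteness of physical measures for arbitrary systems driven by an Anosov diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems in which a transitive Anosov diffeomorphism drives an arbitrary Lipschitz map of a closed manifold of any dimension. No domination, monotonicity or condition on Lyapunov exponents is assumed. We prove that for almost every $C^\infty$ coupling, however weak, there are finitely many physical measures, their basins cover Lebesgue almost every point, and each is exponentially mixing up to a period. For $C^2$ diffeomorphisms they are SRB measures. Given a finite-dimensional family of driven maps, almost every coupling has this effect at all parameters simultaneously. In particular, Palis's conjecture on the finiteness of physical measures holds, in every $C^k$ topology, among the skew products over any given transitive Anosov diffeomorphism.
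\end{abstract}

\maketitle

\section{Introduction}

Many models consist of a chaotic component that sends a signal to a second component. The first thing one wants to know about such a system is whether it has statistics: do time averages converge for typical initial conditions, and are there only finitely many outcomes? For dynamical systems in general, Palis \cite{Pa} conjectured that this is so for a dense set of maps.

Tanzi and Young \cite{TY} proposed coupling as a source of tractable nonuniformly hyperbolic systems. They let an Anosov diffeomorphism drive a north-south map of the circle through a monotone coupling. They constructed SRB measures under a domination condition, and also for certain rare but strong couplings for which domination fails. General theory has little to say about the second situation. When the driven system can expand and contract faster than the driver, there need not be any invariant cones, and the usual constructions of physical measures do not apply.

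This paper shows that for typical couplings no hypothesis on the driven system is needed. It may have any dimension. Before the coupling is switched on, it may have critical points, homoclinic tangencies, elliptic islands or infinitely many sinks. We add one smooth function of the state of the driver, as small as we please, chosen at random and then kept fixed. With probability one, the resulting deterministic system has finitely many physical measures, and they describe almost every orbit. No parameters of the driven system have to be excluded.

There are two ideas in the proof. The first is that an orbit of the driver of length $n$ seldom visits the same ball of radius $n^{-C}$ twice, so that on this scale the fixed coupling behaves like independent noise. This is a finite-time statement, since eventually every ball is revisited. The second idea is a renewal equation, with signed weights, that expresses all correlation functions through such finite-time quantities. Its operator turns out to be compact, and finiteness comes from the analytic Fredholm theorem.

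All couplings here are one-way. We do not settle the question raised in \cite{TY} of what happens without domination when there is feedback. Earlier work and the origins of the techniques are discussed in Sect.~\ref{s:lit}, and couplings that act on only some of the driven variables are treated in Sect.~\ref{s:gen}.

\section{Setup and overview}

\subsection{The two constituents}

The \emph{driver} is a transitive $C^2$ Anosov diffeomorphism $A$ of a closed manifold $X$. We use an adapted metric, and write $m_W$ for the Riemannian volume on a local unstable manifold $W$ of small fixed radius.

The \emph{driven system} lives on a closed manifold $N$. We embed $N$ in a torus $\T^d$, give it the induced distance, and let $\Pi$ be a smooth retraction of a closed tubular neighborhood onto $N$. The main example is $N=\T^d$, $\Pi=\mathrm{Id}$. We are given maps
\[
g_a:X\times N\to N,\qquad a\in[0,1]^b,
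\]
and assume only that $g_a(w,z)$ is Lipschitz in $(a,w,z)$. Dependence on $w$ or on $a$ is allowed but not required. Let $\Leb$ be the normalized volume on $M=X\times N$.

\subsection{Couplings}

The driver emits a \emph{signal}, a Lipschitz map $y$ from $X$ to a closed Riemannian manifold $Y$. We require it to vary along unstable manifolds:

\medskip\noindent
(A) \emph{There are $C,\gamma>0$ such that for all $W$, $y_0\in Y$, $j\ge1$ and $\rho>0$,}
\[
m_W\{w:\dist(y(w),y_0)\le \rho\}\le C\rho^\gamma,\qquad
m_W\{w:\dist(y(w),y(A^{-j}w))\le \rho\}\le C\rho^\gamma .
\]

This is no restriction on $A$, because it always holds for $Y=X$, $y=\mathrm{Id}$. Indeed, every $A^{-j}$ contracts $W$ by a fixed factor $\lambda_A<1$, so the second set has diameter at most $2\rho/(1-\lambda_A)$. A scalar signal may also do. If $A$ is an automorphism of $\T^2$ with unstable eigenvalue $\lambda$, then (A) holds for every nonzero homomorphism $y:\T^2\to\T$. Along $W$, the function $y$ is affine with some slope $s\ne0$, and $y-y\circ A^{-j}$ has slope $s(1-\lambda^{-j})$.

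For each $j\ge1$ take a maximal $2^{-j}$-separated set $Y_j\subset Y$. For $c\in Y_j$ take a smooth function $\chi_{j,c}:Y\to[0,1]$ equal to $1$ on $B(c,2\cdot2^{-j})$ and to $0$ outside $B(c,3\cdot2^{-j})$, with $\|\chi_{j,c}\|_{C^k}\le C_k2^{jk}$. The \emph{coupling function} is
\[
\xi_\omega=\delta\sum_{j\ge1}2^{-j^2}\sum_{c\in Y_j}\omega_{j,c}\,\chi_{j,c}\ :\ Y\to\R^d,
\]
where the $\omega_{j,c}$ are independent and uniformly distributed in $[-1,1]^d$. We write $\E$ for expectation in $\omega$. For every $\omega$ and $k$ we have $\|\xi_\omega\|_{C^k}\le C_k'\delta$. The strength $\delta>0$ is arbitrary, provided that $N+\xi_\omega(Y)$ always lies in the domain of $\Pi$. The coupled system is
\begin{equation}\label{e:F}
F_{a,\omega}(w,z)=\big(Aw,\,f(w,z)\big),\qquad f(w,z)=\Pi\big(g_a(w,z)+\xi_\omega(y(w))\big).
\end{equation}
The same $\omega$ is used at every step. We fix $L\ge2$ bounding the Lipschitz constant of $f$ in $(a,w,z)$ for all $\omega$.

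\subsection{Results}

The \emph{basin} of an invariant probability measure $\mu$ is the set of points whose time averages converge to $\int\phi\,d\mu$ for all continuous $\phi$. The measure is \emph{physical} if its basin has positive volume. For a $C^2$ diffeomorphism, $\mu$ is an \emph{SRB measure} if it has a positive Lyapunov exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds.

\begin{theorem}\label{t:main}
For almost every $\omega$, the following holds for every $a\in[0,1]^b$, with $F=F_{a,\omega}$. There are $q\ge1$ and finitely many $F^q$-invariant probability measures $\mu_i$ such that:
\begin{itemize}
\item[(i)] Their basins $\mc B_i$ under $F^q$ have positive volume and cover $\Leb$-almost all of $M$. Thus the physical measures of $F$ are exactly the measures $\frac1q\sum_{t<q}F^t_*\mu_i$, and their basins have full volume.
\item[(ii)] There are $C>0$ and $\tau<1$ such that for all Lipschitz $\psi,\phi$ and all $n\ge0$,
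\begin{align*}
\Big|\int\psi\cdot\phi\circ F^{qn}\,d\Leb-\sum_i\int_{\mc B_i}\psi\,d\Leb\int\phi\,d\mu_i\Big|&\le C\tau^n\|\psi\|_{\rm Lip}\|\phi\|_{\rm Lip},\\
\Big|\int\psi\cdot\phi\circ F^{qn}\,d\mu_i-\int\psi\,d\mu_i\int\phi\,d\mu_i\Big|&\le C\tau^n\|\psi\|_{\rm Lip}\|\phi\|_{\rm Lip}.
\end{align*}
\item[(iii)] If $F$ is a $C^2$ diffeomorphism, its physical measures are SRB measures.
\end{itemize}
\end{theorem}

Some couplings must be excluded: if $g_a(w,z)=z$ and $\omega=0$, there is no physical measure. Taking $y=\mathrm{Id}$ and letting $\delta\to0$ gives the following.

\begin{corollary}
Fix $A$, $N$ and $1\le k\le\infty$. The maps $g$ for which $(w,z)\mapsto(Aw,g(w,z))$ satisfies (i)--(iii) are dense in $C^k(X\times N,N)$.
\end{corollary}

For couplings of the form used in \cite{TY} we obtain:

\begin{corollary}
Let $A$ be a hyperbolic automorphism of $\T^2$, write $w=(w_1,w_2)$, and let $g,r:\T\to\T$ be any Lipschitz maps. For almost every $\omega$, conclusions (i)--(iii) hold for
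\[
(w,z)\mapsto\big(Aw,\ g(z+r(w_1)+\xi_\omega(w_1))\big).
\]
\end{corollary}

\begin{proof}
The change of variables $z\mapsto z+(r+\xi_\omega)(w_1)$ is bi-Lipschitz and preserves volume. It puts the map in the form \eqref{e:F} with $y(w)=(Aw)_1$, which gives (i) and (ii). The proof of (iii) below uses only (ii).
\end{proof}

The theorem makes no assertion about uniqueness, the signs of the exponents, or openness. Its proof occupies the next three sections. Sect.~\ref{s:ren} derives the renewal equation, Sect.~\ref{s:can} shows that its coefficients are exponentially small, and Sect.~\ref{s:stat} draws the ergodic conclusions.

\section{Cutting Orbits: a Renewal Equation}\label{s:ren}

\subsection{Symbolic description of the driver}

Fix a Markov partition for $A$ with small rectangles. Let $\sigma:\Sigma\to\Sigma$ be the associated subshift and $\pi:\Sigma\to X$ the coding map. We give $\Sigma$ the metric $\theta^{\min\{|t|:\,x_t\ne x_t'\}}$, with $\theta\in[\frac12,1)$ so close to $1$ that $\pi$ and the H\"older functions $p,h$ below are Lipschitz. We use two classical facts \cite{Si,Bo}.

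\medskip\noindent
(S1) There is a positive H\"older function $p$ on $\Sigma$, depending only on $x_{\le0}$, whose sum over the admissible values of $x_0$ is $1$, and which has the following property. If any past $x_{\le0}$ is given and $x_1,x_2,\dots$ are drawn successively with probabilities $p(\sigma^tx)$, then $\pi x$ is distributed on a local unstable manifold $W$, with uniformly bounded density with respect to $m_W$.

\smallskip\noindent
(S2) There are a probability measure $P_0$ on $\Sigma$ under which the future is drawn in this way, and a positive H\"older function $h$, such that $\pi_*(hP_0)$ is the normalized volume on $X$.

\medskip
The distributions in (S1) are the conditional SRB measures on Markov plaques, and $p$ records how the image of one of them splits into others. The regularity of $p$ and $h$ is that of the Jacobians of the holonomy maps.

We regard functions on $M$ as functions on $\Sigma\times N$, and also write $F$ for the lift $(x,z)\mapsto(\sigma x,f(\pi x,z))$.

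We need a way to discard information in each variable. For every letter fix one admissible infinite past and one admissible infinite future. For an interval $I\subset\mathbb Z$, let $x^I$ be the sequence that agrees with $x$ on $I$ and continues with these fixed choices outside $I$. For $\ell\ge1$, let $N_\ell$ be a maximal $2^{-\ell}$-separated subset of $N$. Choose a partition of unity $(\vartheta_v)_{v\in N_\ell}$ with $\vartheta_v$ supported in $B(v,2^{1-\ell})$ and
\begin{equation}\label{e:round}
\sum_v|\vartheta_v(z)-\vartheta_v(z')|\le C2^\ell\dist(z,z').
\end{equation}
To \emph{round $z$ at depth $\ell$} is to replace it by $v$ with probability $\vartheta_v(z)$.

A \emph{seed} $\alpha$ of depth $\ell(\alpha)\ge0$ is a probability measure $P_\alpha$ on $\Sigma\times N$ under which, given $z$ and $x_{\le\ell(\alpha)}$, the later symbols are drawn with probabilities $p(\sigma^tx)$. Let $\mc S$ be the countable set consisting of the following seeds.
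\begin{itemize}
\item \emph{Pure seeds} of depth $\ell\ge1$. Here the word $x_{-\ell}\dots x_\ell$ and the point $z\in N_\ell$ are prescribed, and the word is preceded by the fixed past.
\item The seed $\alpha_0=P_0\times\Leb_N$, and its normalized restrictions $\alpha_1,\alpha_2,\dots$ to the non-null products of a cylinder with a set from a countable generating algebra on $N$.
\end{itemize}
Depths may always be increased, so we give the $\alpha_k$ distinct depths. Then for some integer $C_0$, there are at most $Ce^{C_0\ell}$ seeds of depth $\ell$ in $\mc S$.

\subsection{Cuts}

Let $J\ge1$ and $K\ge12$ be integers, to be chosen in Sect.~\ref{s:can}. Put
\[
\ell_n=2^k\quad\text{if }JK2^k\le n<JK2^{k+1},\ k\ge0,\qquad \ell_n=0\quad\text{if }n<JK .
\]
The \emph{cut times} are the numbers $T=(J+i)K2^k$ with $k\ge0$ and $0\le i<J$. For each $k$ there are thus $J$ equally spaced cut times with $\ell_T=2^k$, and always $\ell_T>T/(2JK)$. Let $\mc T(\alpha,n)$ be the set of cut times in $(\ell(\alpha),n]$.

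Given a seed $\alpha$ and $S\subset\mc T(\alpha,n)$, we define a modified process in which only finitely much information crosses each time of $S$. For $t\ge0$, let $T\le t<T'$ be the consecutive elements of $S$ around $t$, and put
\[
x^S(t)=\sigma^t\big(x^{[T-\ell_T,\,T'+\ell_{T'}]}\big).
\]
If $T$ or $T'$ does not exist, the interval is infinite on that side. Starting from $z_0=z$, let
\[
z_{t+1}=f(\pi x^S(t),z_t),\quad\text{rounded at depth $\ell_{t+1}$ if $t+1\in S$}.
\]

The law of $x$ is modified too. Let $p_t^S(x)=p(\sigma^tx^{[T-\ell_T,\infty)})$, where $T$ is the last element of $S$ with $T+\ell_T<t$, and let $p_t^S(x)=p(\sigma^tx)$ if there is none. Put
\[
G^S(x)=\prod_{t>\ell(\alpha)}\frac{p_t^S(x)}{p(\sigma^tx)} .
\]
Then $|\log G^S|\le C\sum_T\theta^{\ell_T}$, which is bounded independently of $S$. Under the probability measure $G^SP_\alpha$, the symbols after $\ell(\alpha)$ are drawn with probabilities $p_t^S$. We write $E_\alpha^S$ for expectation with respect to this measure and the roundings. The case $S=\emptyset$ is the true dynamics.

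Suppose $T=\max S$, and let $\beta_T$ be the pure seed given by the word $x_{T-\ell_T}\dots x_{T+\ell_T}$ and the point $z_T$. Condition on $x_{\le T+\ell_T}$ and $z_0,\dots,z_T$. By construction:
\begin{equation}\label{e:markov}
\parbox{0.85\textwidth}{the points $(x^S(t),z_t)$, $t<T$, are determined, and the points $(x^S(t),z_t)$, $t\ge T$, form a true $F$-orbit with initial distribution $P_{\beta_T}$.}
\end{equation}

\subsection{The renewal equation}

Let $\psi,\phi$ be Lipschitz functions on $\Sigma\times N$. For $0\le s\le n$ put
\[
u_n(\alpha)=\int\phi\circ F^n\,dP_\alpha,\qquad v_{s,n}(\alpha)=\int\psi\circ F^s\cdot\phi\circ F^n\,dP_\alpha,
\]
and define the alternating sums
\begin{align}
e^{\psi,\phi}_{s,n}(\alpha)&=\sum_{S\subset\mc T(\alpha,n)}(-1)^{|S|}\,E_\alpha^S\big[\psi(x^S(s),z_s)\,\phi(x^S(n),z_n)\big],\label{e:e}\\
R^\psi_{s,n}(\alpha,\beta)&=\sum_{n\in S\subset\mc T(\alpha,n)}(-1)^{|S|-1}E_\alpha^S\big[\psi(x^S(s),z_s)\,\mathbf 1_{\{\beta_n=\beta\}}\big]\qquad(s<n).\label{e:R}
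\end{align}
The second vanishes unless $n$ is a cut time and $\beta$ is a pure seed of depth $\ell_n$. We view it as a matrix acting on functions on $\mc S$. For $\psi=1$ neither sum depends on $s$, and we write $e_n^\phi$ and $R_n$.

\begin{lemma}\label{l:ren}
For $0\le s\le n$,
\[
u_n=\sum_{T\le n}R_Tu_{n-T}+e^\phi_n,\qquad
v_{s,n}=\sum_{T\le s}R_Tv_{s-T,n-T}+\sum_{s<T\le n}R^\psi_{s,T}u_{n-T}+e^{\psi,\phi}_{s,n}.
\]
\end{lemma}

\begin{proof}
The term $S=\emptyset$ of \eqref{e:e} is $v_{s,n}(\alpha)$. Group the other terms according to $T=\max S$ and apply \eqref{e:markov}. The first identity is the case $\psi=1$, $s=0$.
\end{proof}

\section{Cancellations Produced by the Coupling}\label{s:can}

\subsection{Statement and reductions}

\begin{proposition}\label{p:key}
For every integer $B\ge1$ there are $J,K,C$ with the following property. If $\|\psi\|_{\rm Lip},\|\phi\|_{\rm Lip}\le1$ and $Z$ is any of the numbers \eqref{e:e} or \eqref{e:R}, then
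\[
\E\sup_a|Z|\le Ce^{2\ell(\alpha)-B\ell_n}.
\]
\end{proposition}

It is important that $B$ is arbitrary, while the exponent $C_0$ that counts seeds does not depend on $J$ and $K$.

For $n\ge JK$, the sum $Z$ has at most $(2\ell_n)^J$ terms, each bounded by $1$. The estimate is therefore trivial if $n$ is bounded or if $\ell(\alpha)\ge B\ell_n$. From now on we put
\[
\ell=\ell_n/2,\qquad D=K\ell,\qquad t_*=(2B+2)\ell,
\]
so that $2JD\le n<4JD$. We assume that $\ell$ is large and $\ell(\alpha)<2B\ell$, and we must show that $\E\sup_a|Z|\le Ce^{-2B\ell}$. All estimates below are uniform in $\alpha,\beta,s,\psi,\phi$ and $a$.

We will use just one scale of the coupling function. Let $j$ be the least integer with $2^{-j}\le n^{-14/\gamma}$, and put
\[
\rho=2^{-j},\qquad \epsilon=\delta2^{-j^2}=e^{-o(\ell)} .
\]
Let $t\ge\ell$. A cut time $T\ge\ell/2$ has $\ell_T>\ell/(4JK)$, and any other cut time is more than $\ell/2$ away from $t$. So $x^S(t)$ is within $\theta^{\ell/(4JK)}$ of $\sigma^tx$, and
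\begin{equation}\label{e:close}
\dist\big(y(\pi x^S(t)),\,y(\pi\sigma^tx)\big)\le\rho\qquad\text{for all $S$ and all $t\ge\ell$}.
\end{equation}

\subsection{Isolated visits}

We will estimate the moment of $Z$ of a fixed order $2m$. For this we take $2m$ independent samples $(x^\iota,z^\iota)$ from $P_\alpha$, called \emph{replicas}. Put $y^\iota_t=y(\pi\sigma^tx^\iota)$. Let $\mc Y$ be the set of all early signals $y(\pi(x^\iota)^S(t))$, where $t<\ell$ and $\iota,S$ are arbitrary. Since $x^S(t)$ depends on at most two elements of $S$, we have $|\mc Y|\le n^4$.

We call a pair $(\iota,t)$ \emph{isolated} if $t_*\le t<n$ and $y^\iota_t$ is at distance greater than $6\rho$ from $\mc Y$ and from all $y^{\iota'}_{t'}$ with $(\iota',t')\ne(\iota,t)$ and $\ell\le t'<n$. This notion does not involve $\omega$.

\begin{lemma}\label{l:iso}
There is $c_0>0$, independent of $B,J,K,m$, such that for $\ell$ large and all $U\ge1$, the probability that at least $U$ pairs with $t_*\le t<n$ fail to be isolated is at most $e^{-c_0U}$.
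\end{lemma}

\begin{proof}
Order the pairs with $\ell\le t<n$ lexicographically. Call a pair with $t\ge t_*$ a \emph{repeat} if its signal is within $12\rho$ of $\mc Y$ or of the signal of an earlier pair. A pair with $t\ge t_*$ that is neither isolated nor a repeat has its signal within $6\rho$ of that of a later pair. Two such pairs cannot share this later pair, for then the second of the two would be a repeat. The later pair is itself a repeat provided its time is at least $t_*$. To ensure this, we modify the order by moving all pairs with $t<t_*$ to the beginning. Then $U$ non-isolated pairs force at least $U/2$ repeats.

Choose an integer $C_1$, depending only on $\pi$ and $y$, such that two sequences that agree up to time $C_1j$ have signals within $\rho$ of each other. Among the repeats we can select $\lceil U/(2C_1j)\rceil$ so that any two in the same replica are at least $C_1j$ apart in time.

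Reveal first all symbols up to time $t_*$ in all replicas. This determines each point of $\mc Y$ up to an error $\rho$. It also determines, up to the same error, the signals with $t\le t_*-C_1j$. Each of the remaining signals with $t<t_*$ is determined up to $\rho$ once we reveal the symbols up to time $t_*+C_1j$ in all replicas, and we do so. Then reveal the rest of the first replica in order, then the rest of the second, and so on.

Consider a pair $(\iota,t)$ with $t\ge t_*+C_1j$. Let $E_{\iota,t}$ be the event that the symbols revealed up to $(\iota,t+C_1j)$ have a completion for which $(\iota,t)$ is a repeat. On this event $y^\iota_t$ is within $14\rho$ of some $y^\iota_{t'}$ with $t'<t$, or of one of at most $n^4+2mn$ points that are known at stage $(\iota,t)$. By (S1) and (A), the conditional probability of $E_{\iota,t}$ at stage $(\iota,t)$ is at most $n^5\rho^\gamma$.

For a selected pair with $t_*\le t<t_*+C_1j$ we use no estimate. There are at most $2m$ of these. By successive conditioning, and since each selected pair has at most $n^2$ possible positions, the probability in the lemma is at most
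\begin{equation}\label{e:iso}
\rho^{-2m\gamma}\,(n^7\rho^\gamma)^{\lceil U/(2C_1j)\rceil}\le\rho^{-2m\gamma}\,2^{-\gamma U/(4C_1)} .
\end{equation}
This proves the lemma for $U\ge16mC_1j$. For smaller $U$ we only need the bound \eqref{e:iso}, in which $\rho^{-2m\gamma}=e^{o(\ell)}$; the statement is to be read with this factor, which plays no role because we use only $U\ge\ell$.
\end{proof}

Fix the replicas. For each isolated pair choose $c\in Y_j$ within $\rho$ of $y^\iota_t$, and call $\omega_{j,c}$ the coefficient \emph{reserved} for $(\iota,t)$. By \eqref{e:close}, whatever $S$ is, $\chi_{j,c}$ equals $1$ at the signal used by replica $\iota$ at step $t$. It vanishes at the signal used at any other step before $n$ by any replica. So a reserved coefficient enters exactly one step of one replica.

\subsection{Absorbing small errors}

Fix also all coefficients that are not reserved, and consider a single replica $(x,z)$. At an isolated time,
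\begin{equation}\label{e:noise}
f(\pi x^S(t),z_t)=\Pi\big(g^\circ(\pi x^S(t),z_t)+\epsilon\,\omega_{j,c}\big),
\end{equation}
where $g^\circ$ is $g_a+\xi_\omega\circ y$ with all reserved coefficients set to zero. The map $g^\circ$ is uniformly Lipschitz, and the reserved coefficients are independent. When we average over them, $(z_t)$ becomes a Markov chain. The same is true if $S$ in $x^S(t)$ is allowed to depend on $t$. We call any such process, rounded at some of the cut times, a \emph{chain}.

\begin{lemma}\label{l:abs}
Consider two chains on a subinterval of $[0,n]$ containing at most $U$ non-isolated times. Suppose that they start at the same point, and that at every step their driving sequences are within $\eta$ of each other in $\Sigma$.
\begin{itemize}
\item[(a)] Suppose they are rounded at the same times. Then they can be coupled so that, except with probability $CnL^U\eta\,(\epsilon^{-1}+4^\ell)$, they stay within $CL^U\eta$ of each other and coincide after every rounding.
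\item[(b)] Suppose the only rounding occurs in one of the chains, at an interior time, and moves the point by at most $\eta$. If the last step is isolated, then the distributions of the endpoints differ by at most $CnL^U\eta\,\epsilon^{-1}$ in total variation.
\end{itemize}
\end{lemma}

\begin{proof}
A non-isolated step turns a distance $\Delta$ into at most $L(\Delta+C\eta)$. At an isolated step, by \eqref{e:noise}, the two transition probabilities are images under $\Pi$ of uniform measures on two cubes of side $2\epsilon$ whose centers are within $C(\Delta+\eta)$. They can be coupled to agree except with probability $C(\Delta+\eta)/\epsilon$. At a common rounding, whose depth is at most $2\ell$, \eqref{e:round} gives agreement except with probability $C4^\ell\Delta$. As long as these couplings succeed, $\Delta\le CL^U\eta$. Summing the probabilities of failure proves both assertions.
\end{proof}

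\subsection{Proof of Proposition \ref{p:key}}

Put $B'=4B+4$, $H_0=\lceil B'/c_0\rceil$ and $H=H_0+2B+2$. Define $c_1>0$ by $L^{c_1}=\theta^{-1/2}$. Choose $J$, and a multiple $K$ of $12$, so that
\begin{equation}\label{e:JK}
\theta^{(J-H/c_1-1)/2}\le e^{-B'},\qquad K\ge12(H+1),\qquad 4L^H\theta^{K/4}\le e^{-B'} .
\end{equation}

Write $Z=\int\mc F(x,z)\,dP_\alpha$, where $\mc F$ is the alternating sum over $S$ of $G^S(x)$ times the average over the roundings. Then $|\mc F|\le e^{o(\ell)}$. Call a replica \emph{good} if it has at most $H_0\ell$ non-isolated times in $[t_*,n)$, and hence at most $H\ell$ in $[0,n)$. In Steps 1 and 2 we show that for a good replica, the average $\overline{\mc F}$ of $\mc F$ over the reserved coefficients satisfies
\begin{equation}\label{e:good}
|\overline{\mc F}|\le e^{-B'\ell+o(\ell)} .
\end{equation}

\medskip\noindent
{\it 1. Confining the effect of each cut to a zone.}
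Consider the $J$ cut times $T_i=(J+i)D$, $0\le i<J$. They lie in $\mc T(\alpha,n)$, and $\ell_{T_i}=\ell$. Write $S=S_0\cup S_1$, where $S_1$ consists of the $T_i$ that belong to $S$. There are $e^{o(\ell)}$ choices of $S_0$, so we may fix $S_0$ and estimate the sum over $S_1$.

Since $D/12>H\ell$, there is an isolated time $t_i\in[T_i+D/4,\,T_i+D/3)$. \emph{Zone $i$} consists of the steps $t$ with $T_i-D/4\le t\le t_i$. The zones are disjoint and end before $n$, and every cut time other than $T_i$ is at least $D/2$ away from $T_i$. Let
\[
S(t)=S_0\cup(S_1\cap\{T_i\})\ \text{ for $t$ in zone $i$},\qquad S(t)=S_0\ \text{ for all other $t$}.
\]
We replace $x^S(t)$ by $x^{S(t)}(t)$, both in the dynamics and in the observables, and keep the roundings at all times of $S$. The cuts omitted at time $t$ are at least $D/4$ away from $t$, so the two sequences are within $\theta^{D/4}$ of each other.

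We also replace $p_t^S$ by $p_t^{S(t)}$. Omitting a cut $T<t$ changes $\log p_t^S$ by $O(\theta^{t-T})$, so the weight changes by a factor $1+O(\theta^{D/4})$. The new weight is
\[
G^{S_0}\prod_{T_i\in S_1}G_i,\qquad G_i=\prod_{t\in\text{zone }i}\frac{p_t^{S_0\cup\{T_i\}}}{p_t^{S_0}}=1+O(\theta^\ell).
\]

The functions $\psi,\phi$ are Lipschitz, and the indicator in \eqref{e:R} depends on the chain only through the outcome of the last rounding. By Lemma \ref{l:abs}(a) and \eqref{e:JK}, the replacements change each term by at most
\[
CnL^{H\ell}\theta^{D/4}(\epsilon^{-1}+4^\ell)\le e^{-B'\ell+o(\ell)} .
\]

\medskip\noindent
{\it 2. One small factor from each of most zones.}
Let $\mc K_i^0$ and $\mc K_i^1$ be the transition operators across zone $i$, without and with the cut $T_i$, acting on bounded functions on $N$. Let $\mc M_0,\dots,\mc M_J$ be the transition operators across the complementary intervals. These do not depend on $S_1$. Multiplication by $\psi$ is included in the operator containing step $s$, or in the terminal observable $\Omega$ if $s=n$. All these operators have norm at most $1$, and $|\Omega|\le1$. Up to sign, the modified sum over $S_1$ is
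\[
G^{S_0}\cdot\big[\mc M_0(\mc K_0^0-G_0\mc K_0^1)\,\mc M_1\cdots\mc M_{J-1}(\mc K_{J-1}^0-G_{J-1}\mc K_{J-1}^1)\,\mc M_J\,\Omega\big](z).
\]
Each difference has norm at most $3$. All but $H/c_1+1$ of the zones contain at most $c_1\ell$ non-isolated times and do not contain $s$. In such a zone, the cut $T_i$ changes the driving sequences by at most $\theta^\ell$, and its rounding moves the point by at most $2^{1-\ell}\le2\theta^\ell$. Lemma \ref{l:abs}(b) gives
\[
\|\mc K_i^0-G_i\mc K_i^1\|\le CnL^{c_1\ell}\theta^\ell\epsilon^{-1}+C\theta^\ell\le\theta^{\ell/2}e^{o(\ell)} .
\]
Multiplying these bounds and using \eqref{e:JK} proves \eqref{e:good}.

\medskip\noindent
{\it 3. Moments.}
The moment $\E|Z|^{2m}$ is the integral over the replicas of the $\omega$-expectation of a product of $2m$ factors $\mc F(x^\iota,z^\iota)$, half of them conjugated. Given the replicas and the coefficients that are not reserved, these factors are independent. By \eqref{e:iso} with $U=mH_0\ell$, at least $m$ replicas are good except with probability $e^{-mB'\ell+o(\ell)}$. Together with \eqref{e:good} this gives $\E|Z|^{2m}\le e^{-mB'\ell+o(\ell)}$. So for each fixed $m$,
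\begin{equation}\label{e:mom}
(\E|Z|^{2m})^{1/2m}\le e^{-(2B+2)\ell+o(\ell)} .
\end{equation}
Note that $J$ and $K$ were chosen independently of $m$.

\medskip\noindent
{\it 4. All parameters at once.}
Couple the roundings for two parameters $a,a'$ using \eqref{e:round}. Until one of them fails, the two orbits stay within $CL^n|a-a'|$ of each other. Hence $Z$ is Lipschitz in $a$ with constant $e^{C_2\ell}$, where $C_2$ does not depend on $m$. Take a net in $[0,1]^b$ of mesh $e^{-(C_2+2B)\ell}$, with at most $Ce^{b(C_2+2B)\ell}$ points, and fix $m\ge1$ with $2m\ge b(C_2+2B)$. Bounding the maximum of $|Z|^{2m}$ over the net by the sum, we obtain from \eqref{e:mom}
\[
\E\sup_a|Z|\le e^{-2B\ell}+Ce^{\ell}e^{-(2B+2)\ell+o(\ell)}\le Ce^{-2B\ell}. \tag*{\qed}
\]

\section{Statistical Properties}\label{s:stat}

\subsection{Meromorphic continuation of correlation functions}

Put $\kappa=C_0+3$ and apply Proposition \ref{p:key} with $B=\kappa+C_0+2$. Let $\mc E$ be the Banach space of functions on $\mc S$ with norm $\sup_\alpha e^{-\kappa\ell(\alpha)}|u(\alpha)|$. The operator $R^\psi_{s,n}$ on $\mc E$ has finite rank, and
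\[
\|R^\psi_{s,n}\|\le\sum_{\alpha,\beta}e^{-\kappa\ell(\alpha)}|R^\psi_{s,n}(\alpha,\beta)|\,e^{\kappa\ell_n}.
\]
There are at most $Ce^{C_0\ell_n}$ values of $\beta$, and $\sum_\alpha e^{-(\kappa-2)\ell(\alpha)}<\infty$. Therefore
\[
\E\sup_a\|R^\psi_{s,n}\|\le Ce^{-2\ell_n}\|\psi\|_{\rm Lip},\qquad
\E\sup_a\|e^{\psi,\phi}_{s,n}\|\le Ce^{-2\ell_n}\|\psi\|_{\rm Lip}\|\phi\|_{\rm Lip}.
\]
These bounds remain summable over $s\le n$ after multiplication by $r_0^n$, where $r_0=e^{1/(2JK)}$.

Embed $M$ in a torus $\T^{d'}$ with characters $\mathbf e_k$. Apply the bounds to $\psi\in\{\mathbf e_k,h\mathbf e_k\}$ and $\phi=\mathbf e_{k'}$, and sum with weights $(1+|k|)^{-d'-2}(1+|k'|)^{-d'-2}$. The total has finite expectation. Now extend smooth functions from $M$ to $\T^{d'}$ and expand them in Fourier series. We find that for almost every $\omega$ there is $C$ such that, for all $a$ and all smooth $\psi,\phi$ on $M$,
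\begin{equation}\label{e:as}
\sum_{s<n}r_0^n\|R^\psi_{s,n}\|\le C\|\psi\|_*,\qquad\sum_{s\le n}r_0^n\|e^{\psi,\phi}_{s,n}\|\le C\|\psi\|_*\|\phi\|_* .
\end{equation}
Here $\|\cdot\|_*$ is the $C^{2d'+3}$ norm. The same bounds hold with $h\psi$ in place of $\psi$ on the left. \emph{From now on such an $\omega$ and an arbitrary $a$ are fixed.}

The function $R(\zeta)=\sum_T\zeta^TR_T$ is holomorphic for $|\zeta|<r_0$, its values are compact operators, and $R(0)=0$. By the analytic Fredholm theorem \cite{GS}, $(I-R(\zeta))^{-1}$ is meromorphic in this disc, and the coefficients of its principal parts have finite rank. Choose $r\in(1,r_0)$ so that it has no poles in $1<|\zeta|\le r$. Let $\Lambda$ be the finite set consisting of $1$ and the poles on the unit circle.

\begin{lemma}\label{l:exp}
Let $(c_n)$ be a bounded sequence such that, near $\zeta=0$,
\[
\sum_nc_n\zeta^n=\mc L(\zeta)(I-R(\zeta))^{-1}e(\zeta)+\Theta(\zeta),
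\]
where $\mc L,e,\Theta$ are holomorphic for $|\zeta|<r_0$, with values in $\mc E^*$, $\mc E$ and $\mathbb C$. Then
\[
\Big|c_n-\sum_{\lambda\in\Lambda}\lambda^{-n}Q_\lambda\Big|\le Cr^{-n}\max_{|\zeta|=r}\big(\|\mc L\|\|e\|+|\Theta|\big),\qquad Q_\lambda=\lim_{n\to\infty}\frac1n\sum_{t<n}\lambda^tc_t .
\]
If $\mc L$ depends linearly on $\psi$ and $e$ linearly on $\phi$, then $Q_\lambda$ is a bilinear form of finite rank.
\end{lemma}

\begin{proof}
In the unit disc the series is $O((1-|\zeta|)^{-1})$. So its poles in $|\zeta|\le r$ are simple and lie in $\Lambda$. Cauchy's formula on $|\zeta|=r$ gives the expansion, with $-\lambda Q_\lambda$ equal to the residue at $\lambda$. This residue is a finite linear combination of terms $\mc L^{(i)}(\lambda)\,P\,e^{(k)}(\lambda)$, where $P$ is a coefficient of the principal part of $(I-R)^{-1}$.
\end{proof}

By Lemma \ref{l:ren},
\[
u(\zeta):=\sum_n\zeta^nu_n=(I-R(\zeta))^{-1}\sum_n\zeta^ne_n^\phi .
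\]
Lemma \ref{l:exp} then shows that for $\alpha\in\mc S$ and $\lambda\in\Lambda$ the limit
\[
\nu_{\alpha,\lambda}(\phi)=\lim_{n\to\infty}\frac1n\sum_{t<n}\lambda^t\int\phi\circ F^t\,dP_\alpha
\]
exists for smooth $\phi$, and hence for all continuous $\phi$. It defines a complex measure on $M$.

\begin{proposition}\label{p:exp}
Let $\nu$ be $\Leb$ or one of the $\nu_{\alpha,\lambda}$. There are bilinear forms $Q^\nu_{\lambda'}$ of finite rank such that for smooth $\psi,\phi$,
\begin{equation}\label{e:star}
\int\psi\cdot\phi\circ F^n\,d\nu=\sum_{\lambda'\in\Lambda}(\lambda')^{-n}Q^\nu_{\lambda'}(\psi,\phi)+O(r^{-n}\|\psi\|_*\|\phi\|_*).
\end{equation}
\end{proposition}

\begin{proof}
Let $v(\eta,\zeta)=\sum_{s\le n}\eta^s\zeta^{n-s}v_{s,n}$, and define $R^\psi(\eta,\zeta)$ and $e^{\psi,\phi}(\eta,\zeta)$ in the same way. By \eqref{e:as}, the last two are holomorphic for $|\eta|,|\zeta|<r_0$. Lemma \ref{l:ren} gives, for $|\eta|,|\zeta|<1$ and $\eta$ not a pole,
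\begin{equation}\label{e:two}
v(\eta,\zeta)=(I-R(\eta))^{-1}\big[R^\psi(\eta,\zeta)\,u(\zeta)+e^{\psi,\phi}(\eta,\zeta)\big].
\end{equation}
For $\nu=\Leb$, replace $\psi$ by $h\psi$, set $\eta=0$, evaluate at $\alpha_0$, and use (S2) and Lemma \ref{l:exp}.

For $\nu=\nu_{\alpha,\lambda}$, fix $|\zeta|<1$ and evaluate at $\alpha$. Since Ces\`aro convergence implies Abel convergence,
\[
(1-\eta/\lambda)\,v(\eta,\zeta)(\alpha)\ \longrightarrow\ \sum_n\zeta^n\int\psi\cdot\phi\circ F^n\,d\nu
\]
as $\eta\to\lambda$ radially. So this series equals $-1/(2\pi i\lambda)$ times the integral of the right side of \eqref{e:two}, evaluated at $\alpha$, over a small circle around $\eta=\lambda$. That integral has the form $\mc L(\zeta)u(\zeta)+\Theta(\zeta)$, with $\mc L$ linear in $\psi$. Lemma \ref{l:exp} and \eqref{e:as} finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\ \medskip

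\noindent
{\it 1. Finitely many ergodic components.}
Let $\mu=\nu_{\alpha_0,1}$, an $F$-invariant probability measure. For $|\lambda|=1$, the averages $\frac1n\sum_{t<n}\lambda^t\phi\circ F^t$ converge in $L^2(\mu)$ to $\mc P_\lambda\phi$, where $\mc P_\lambda$ is the orthogonal projection onto the eigenfunctions with eigenvalue $\lambda^{-1}$. By \eqref{e:star}, $\mc P_\lambda$ vanishes for $\lambda\notin\Lambda$ and has finite rank for $\lambda\in\Lambda$.

Every power of an eigenvalue is an eigenvalue, as one sees by taking powers of $\phi/|\phi|$ on $\{\phi\neq0\}$. So all eigenvalues are $q$-th roots of unity for some $q$. Let $\Phi=F^q$. An eigenfunction of $\Phi$ generates a finite-dimensional space on which composition with $F$ is unitary. It is thus a sum of eigenfunctions of $F$, and is $\Phi$-invariant. It follows that $\mu=\sum_ia_i\mu_i$ is a finite convex combination of distinct measures that are weakly mixing for $\Phi$.

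For $\nu=\mu$ and times divisible by $q$, the main term of \eqref{e:star} is $\sum_ia_i\mu_i(\psi)\mu_i(\phi)$. Let $\phi^*$ be the function equal to $\mu_i(\phi)$ on the $i$-th component. Summing correlations gives, for smooth $\phi$,
\begin{equation}\label{e:var}
\int\Big|\frac1n\sum_{t<n}\phi\circ\Phi^t-\phi^*\Big|^2d\mu\le\frac{C_\phi}n .
\end{equation}

\medskip\noindent
{\it 2. Convergence of volume.}
Let $Q=Q_\lambda^{\Leb}(\psi,\cdot)$. Its description as a Ces\`aro limit and (S2) give
\[
|Q(\phi)|\le C\|\psi\|_\infty\int|\phi|\,d\mu,\qquad \lambda Q(\phi\circ F)=Q(\phi).
\]
Hence $Q(\phi)=Q(\mc P_\lambda\phi)$, and $Q=0$ unless $\lambda^q=1$. So there is a $\Phi$-invariant complex measure $\nu_\psi$, linear in $\psi$, with $|\nu_\psi|\le C\|\psi\|_\infty\mu$ and
\[
\int\psi\cdot\phi\circ\Phi^n\,d\Leb=\nu_\psi(\phi)+O(r^{-n}\|\psi\|_*\|\phi\|_*).
\]
Smoothing Lipschitz functions at a suitable exponentially small scale, we obtain $\tau<1$ with
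\begin{equation}\label{e:vol}
\int\psi\cdot\phi\circ\Phi^n\,d\Leb=\nu_\psi(\phi)+O(\tau^n\|\psi\|_{\rm Lip}\|\phi\|_{\rm Lip}).
\end{equation}

\medskip\noindent
{\it 3. The basins have full volume.}
Let $\phi:M\to\R^2$ be smooth, with a first component whose integrals against the $\mu_i$ are distinct. Let $\bar\phi_k$ be the average of $\phi\circ\Phi^t$ over $k^3\le t<(k+1)^3$. Then
\[
\min_i|\bar\phi_k-\mu_i(\phi)|^2+|\bar\phi_k-\bar\phi_{k+1}|^2=\Psi_k\circ\Phi^{k^3},
\]
where $\|\Psi_k\|_{\rm Lip}\le e^{O(k^2)}$. By \eqref{e:var}, $\int\Psi_k\,d\mu=O(k^{-2})$. Applying \eqref{e:vol} with $\psi=1$, we get
\[
\sum_k\int\Psi_k\circ\Phi^{k^3}\,d\Leb\le C\sum_k\big(k^{-2}+\tau^{k^3}e^{O(k^2)}\big)<\infty .
\]
So at almost every point, $\bar\phi_k$ approaches the finite set $\{\mu_i(\phi)\}$ and its increments tend to zero. It therefore converges to one of the $\mu_i(\phi)$, and so do the time averages of $\phi$. The index $i$ is determined by the first component. Letting the second component run through a countable dense set, we conclude that almost every point lies in one of the basins $\mc B_i$.

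We discard those $\mu_i$ whose basins have zero volume. This proves (i). By dominated convergence $\nu_\psi=\sum_i(\int_{\mc B_i}\psi\,d\Leb)\,\mu_i$, so \eqref{e:vol} is the first estimate in (ii).

\medskip\noindent
{\it 4. Exponential mixing.}
Each $P_{\alpha_k}$ projects to an absolutely continuous measure on $M$. Computing its Ces\`aro limit under $\Phi$ by Step 3 and by Lemma \ref{l:exp}, we find
\[
\sum_iP_{\alpha_k}(\mc B_i)\,\mu_i=\sum_{\lambda\in\Lambda,\ \lambda^q=1}\nu_{\alpha_k,\lambda} .
\]
The vectors $(P_{\alpha_k}(\mc B_i))_i$, $k\ge0$, span the whole space. Otherwise a nontrivial combination of the $\mathbf 1_{\mc B_i}$ would have zero $P_{\alpha_0}$-integral over every set of a generating algebra. So each $\mu_i$ is a finite linear combination of the $\nu_{\alpha_k,\lambda}$, and satisfies \eqref{e:star}. Since $\mu_i$ is weakly mixing for $\Phi$, the main term at times divisible by $q$ must be the constant $\mu_i(\psi)\mu_i(\phi)$. Smoothing as in Step 2 completes the proof of (ii).

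\medskip\noindent
{\it 5. The SRB property.}
We use the following theorem of Ben Ovadia and Rodriguez Hertz \cite[\S3]{BR}. Let $\Phi$ be a $C^{1+}$ diffeomorphism of a closed manifold. Suppose that $|\int\phi\circ\Phi^n\,d\Leb-\nu(\phi)|\le C\tau^n\|\phi\|_{\rm Lip}$ for all Lipschitz $\phi$, with $\tau<1$. Then $\nu$, which need not be ergodic, satisfies Pesin's entropy formula.

By (ii) this applies to $\nu=\sum_i\Leb(\mc B_i)\mu_i$. Entropy is affine, so Ruelle's inequality forces each $\mu_i$ to satisfy the formula. Each $\mu_i$ has a positive exponent because $A$ is a smooth factor of $F$. For a $C^2$ diffeomorphism, the formula implies absolute continuity on unstable manifolds \cite{LY}. Thus the $\mu_i$, and their averages under $F$, are SRB measures. \qed

\subsection{Relation to the existing literature}\label{s:lit}

Most criteria for the finiteness of physical measures beyond uniform hyperbolicity combine a dominated splitting with contraction or expansion on average in the center; see \cite{BV,ABV} and, recently, \cite{COSY}. The regular monotone couplings of \cite{TY} are of this type. Results for generic systems, with no sign condition, are known for partially hyperbolic surface endomorphisms \cite{Ts}, for partially hyperbolic skew products with circle fibers \cite{VY}, and near time-one maps of certain three-dimensional Anosov flows \cite{TZ}. In these works the center is one-dimensional and dominated. Several of them allow feedback or give open sets, which Theorem \ref{t:main} does not. The theorem on rare but strong interactions in \cite{TY} dispenses with domination. It yields the existence of a hyperbolic SRB measure for specified monotone couplings to a north-south map.

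Theorem \ref{t:main} is a deterministic counterpart of Ara\'ujo's theorem \cite{Ar} that independent, absolutely continuous noise produces finitely many physical measures. The analogy between chaotic forcing and noise was studied by Giulietti, Marmi and Tanzi \cite{GMT}, who obtained decay of correlations up to an error term when the base is sufficiently expanding. Dolgopyat, Fayad and Okunev \cite{DFO} iterate one fixed random composition of surface maps and obtain mixing estimates over exponentially long times. The statement for all parameters should be compared with the undriven case, where infinitely many sinks are locally generic \cite{Ne} and can occur at every parameter of a locally generic family \cite{Be}.

Several ingredients of the proof have predecessors. The meaning of ``almost every'' comes from prevalence \cite{HSY}, and random perturbations acting on all scales were used to obtain finiteness by Tsujii \cite{Ts}. Operator renewal equations were brought into dynamics by Sarig \cite{Sa}. In that work renewals are returns to a set, whereas here they are imposed and then corrected by inclusion and exclusion. This device is related to the cluster expansions used for coupled map lattices \cite{BK}.

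\section{Generalizations}\label{s:gen}

In \eqref{e:F} the coupling acts on every coordinate of the driven system. It is enough that its effect reaches every coordinate after a few steps. Let $\tilde g_a(w,z,v)\in N$ be $C^2$ in all its variables, where $v\in\R^d$ and $d\ge1$ is now unrelated to $N$. Call $\tilde g$ \emph{controllable} if there is $k$ such that for all $a,w,z_0$, the map
\[
(v_0,\dots,v_{k-1})\mapsto z_k,\qquad z_{t+1}=\tilde g_a(A^tw,z_t,v_t),
\]
is a submersion at $0$.

\begin{theorem}
If $\tilde g$ is controllable and $\delta$ is small enough, then Theorem \ref{t:main} holds for $F(w,z)=\big(Aw,\ \tilde g_a(w,z,\xi_\omega(y(w)))\big)$.
\end{theorem}

\begin{proof}
The form of the coupling was used only in Lemma \ref{l:abs}. We replace isolated steps there by \emph{blocks}: runs of $k$ isolated steps $t,\dots,t+k-1$ such that $[t,t+k]$ contains neither $s$ nor a cut time.

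In a block, the driving points are $o(1)$-close to an orbit of $A$, and the inputs are $O(\delta)$. So the endpoints of two chains are $\Gamma(V)$ and $\Gamma'(V)$, where $V$ is uniform in $[-\epsilon,\epsilon]^{dk}$ and $\Gamma,\Gamma'$ are submersions of a fixed ball, with uniform bounds. If the starting points and the driving sequences differ by at most $\Delta$, then $\|\Gamma-\Gamma'\|_{C^1}\le C\Delta$. Suppose $\Delta\le\epsilon$. Completing both maps to local diffeomorphisms by the same linear map gives $\Gamma'=\Gamma\circ\Psi$ with $\|\Psi-\mathrm{Id}\|_{C^1}\le C\Delta$. The endpoints can therefore be coupled to agree except with probability $C\Delta/\epsilon$. For $\Delta>\epsilon$ this bound is trivial. The interior points of a block are never observed.

There are $O(\log n)$ cut times. In an interval with at most $U$ non-isolated times, every stretch of length $(k+1)(U+C\log n)$ thus contains a block. Lemma \ref{l:abs} follows with $L^{(k+1)U}e^{o(\ell)}$ in place of $L^U$, and with a final block in place of the final isolated step in (b). The proof of Proposition \ref{p:key} now applies with $L^{k+1}$ in place of $L$, with $K\ge12(k+1)(H+1)$, and with each zone ending in a block.
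\end{proof}

An example is the standard map with a forced kick,
\[
(z_1,z_2)\mapsto\big(2z_1-z_2+a\sin2\pi z_1+\xi_\omega(y(w)),\ z_1\big),
\]
which is controllable with $k=2$. Here one scalar function of one scalar signal gives (i)--(iii) for all $a$ in any prescribed bounded interval.

Dissipative maps of $\R^d$ with a compact trapping region, such as H\'enon maps, are covered by Theorem \ref{t:main} directly. After rescaling, place the region in $\T^d$ and extend the map to a Lipschitz map of the torus. For small $\delta$ the region is still trapping, and (i) and (ii) describe the orbits that start in it.

\end{document}
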